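# Special Lagrangian lifts of tropical hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that tropical hypersurfaces of any dimension, with arbitrary weights and arbitrary vertices, are limits of smooth embedded special Lagrangian submanifolds of $T^*T^n$. The construction uses no gluing. It solves one obstacle problem and reflects the solution across the free boundary. Periodic tropical hypersurfaces give compact special Lagrangians in flat tori. For these we determine an entire connected component of the moduli space and its compactification, under a phase inequality that we show is sharp. We also realize tropical surfaces by embedded special Lagrangians in compact Calabi–Yau threefolds with holonomy $SU(3)$.

## 1. Introduction

### Previous results

Tropical varieties in the base of an SYZ fibration are expected to lift to special Lagrangian submanifolds. Lagrangian lifts, without the special condition, were constructed by Mikhalkin [Mi] for curves, by Matessi [Ma] for smooth hypersurfaces in $\mathbb R^2$ and $\mathbb R^3$, and by Hicks [Hi] for hypersurfaces. In complex dimension two, special Lagrangian lifts come from holomorphic curves by hyperkähler rotation.

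In higher dimensions, Yang Li [L1] constructed the special Lagrangian pair of pants, which lifts the tropical hyperplane. His stated long-term goal is to glue such pieces in the pattern of a tropical hypersurface. Chiu, Li and Lin [CLL] then lifted locally planar tropical *curves* with unit weights; see [L2] for a partial converse. They list tropical varieties of dimension at least two as an open direction. To my knowledge, the hyperplane was the only known case there, apart from products and coverings.

On the compact side, special Lagrangian connected sums have been constructed when the necks are small [YL, DL, Jo]. Neighbourhoods of certain boundary points of moduli spaces are also understood [Im]. These results are perturbative.

This paper solves the hypersurface case in every dimension.

### Setting

Let $n\ge2$, let $M\subset\mathbb R^n$ be any lattice, and put
$$X=\mathbb C^n/2iM,\qquad \omega=\sum dy_j\wedge dx_j,\qquad \Omega=\bigwedge(dy_j+i\,dx_j),\qquad \mathrm{pr}(y+ix)=y .$$
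As $M$ varies, these are all the Euclidean structures on $T^*T^n$ considered in [L1, CLL]. *Special Lagrangian* means calibrated by $\operatorname{Im}\Omega$, which is phase $(n-1)\pi/2$ in the convention of [L1]. For a symmetric matrix $H$ with eigenvalues $\lambda_j$, write $F(H)=\sum\arctan\lambda_j$.

We consider functions $\psi=\max_{m\in A}\ell_m$, where $\ell_m(y)=\langle m,y\rangle-h_m$, of two types.

* **(F)** $A\subset M$ is finite, and its convex hull $P$ has nonempty interior.
* **(P)** $A=M$ and $h_m=\frac12\langle Q^{-1}m,m\rangle+c_m$. Here $Q$ is symmetric and positive definite, $\Lambda$ is a lattice with $Q\Lambda\subset M$, and $c$ is a function on $J=M/Q\Lambda$. We put $P=\mathbb R^n$ and $q(y)=\frac12\langle Qy,y\rangle$. Then $\psi-q$ is $\Lambda$-periodic.

The tropical hypersurface $\Gamma$ is the corner locus of $\psi$. Up to translation, every finite or periodic tropical hypersurface with a vertex arises this way. One without a vertex is the product of a lower-dimensional one and a linear space.

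We call $\Gamma$ *smooth* if the subdifferential $\partial\psi(y)$ at each vertex is a unimodular simplex. Its piecewise linear lift is
$$\Gamma^{PL}=\{y\pm ix:\ y\in\Gamma,\ x\in\partial\psi(y)\}\subset X .$$

**Definition.** A *potential* for $\psi$ is a convex function $\phi\in C^1(\mathbb R^n)$ such that $\phi-\psi$ is nonnegative and bounded, and $\phi$ is a $C^2$ solution of
$$F(D^2\phi)=\pi/2\quad\text{on }\{\phi>\psi\}.$$
Put $K_m=\{\phi=\ell_m\}$. If $K_m$ has nonempty interior, we call $m$ *active* and $K_m$ a *hole*. All other points of $M$ are *inactive*. Define
$$\mathcal A=\mathbb R^n\setminus\bigcup_m\operatorname{int}K_m,\qquad L(\psi)=\{y\pm i\nabla\phi(y):y\in\mathcal A\}\subset X .$$

### Results

**Theorem 1 (existence and regularity).** *Let $\psi$ be of type (F), or of type (P) with $F(Q)<\pi/2$. Then $\psi$ has a unique potential $\phi$, and the following hold.*

*(a) The holes form a locally finite disjoint family of convex sets. Their boundaries are real analytic with positive principal curvatures. The gradient $\nabla\phi$ maps $\operatorname{int}\mathcal A$ diffeomorphically onto $\operatorname{int}P$ minus the active points.*

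*(b) $L(\psi)$ is a connected, properly immersed, real analytic special Lagrangian without boundary, parametrized by the double of $\mathcal A$. Its only self-intersections are transverse double points, one for each inactive point of $M\cap\operatorname{int}P$.*

*(c) For every $\delta>0$ there is $\psi'$ of the same type, with the same $P$, or the same $Q$ and $\Lambda$, such that $\phi\le\phi'\le\phi+\delta$ and $L(\psi')$ is embedded.*

Put $\psi_\tau(y)=\tau\psi(y/\tau)$. Its corner locus is $\tau\Gamma$.

**Theorem 2 (tropical correspondence).** *Let $\psi$ be any function of type (F) or (P). For all large $\tau$ there is a connected, properly embedded special Lagrangian $L_\tau\subset X$ with the following properties, where $C$ is independent of $\tau$.*

*(a) $\tau^{-1}\mathrm{pr}(L_\tau)$ is within Hausdorff distance $C/\tau$ of $\Gamma$. The image of $L_\tau$ under $y+ix\mapsto y/\tau+ix$ is within Hausdorff distance $C/\sqrt\tau$ of $\Gamma^{PL}$.*

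*(b) The weights of $\Gamma$ are realized: $\tau^{1-n}(\tau^{-1}\mathrm{pr})_*\mathrm{vol}_{L_\tau}$ converges weakly to $2\Delta\psi$. On the facet separating slopes $m$ and $m'$, this measure is $2|m-m'|\,\mathcal H^{n-1}$.*

*(c) If $\Gamma$ is smooth, then $L_\tau=L(\psi_\tau)$, and it is homeomorphic to $\Gamma^{PL}$. For each vertex $y_0$, the translates $L_\tau-\tau y_0$ converge smoothly on compact sets to a copy of Li's pair of pants.*

*In type (P), $L_\tau$ descends to a compact embedded submanifold of a flat torus.*

Part (c) carries out Li's programme in $T^*T^n$. It also extends Matessi's theorem [Ma, Theorem 1.1] to all dimensions, with special Lagrangians in place of Lagrangians.

Theorem 1 holds far from the tropical limit too, and this gives global information. Fix $Q,\Lambda$ as in (P), let $N=|J|$, and consider the flat Calabi–Yau torus
$$\mathbb X=\mathbb C^n/\{\lambda+i(Q\lambda+2m):\lambda\in\Lambda,\ m\in M\}.$$
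The flat Lagrangian tori $Z_\pm=\{y\pm iQy\}$, oriented by $dy$, meet in $N$ points. Put $\gamma=[Z_+]-[Z_-]$ and
$$V=\operatorname{Re}\det(I+iQ)\operatorname{vol}(\mathbb R^n/\Lambda),\qquad \mathcal V=\Big\{a\in\mathbb R_{\ge0}^J:\sum a_m=V\Big\}.$$
Let $\mathcal V^\circ$ be the part of this simplex where all $a_m>0$. The group $J$ acts freely on $\mathcal V\times\mathbb X$ by $m\cdot(a,t)=(a_{\bullet-m},\,t-Q^{-1}m-im)$.

**Theorem 3 (moduli and sharpness).** *Let $n\ge3$.*

*(a) Suppose $F(Q)<\pi/2$. For each $a\in\mathcal V$ there is a potential of type (P), unique up to a constant, with $\operatorname{vol}K_m=a_m$ for all $m$. It gives a compact special Lagrangian $L_a\subset\mathbb X$ in the class $\gamma$, with one transverse double point for each vanishing $a_m$. For $a\in\mathcal V^\circ$ it is embedded and diffeomorphic to $T^n\#T^n\#(N-1)(S^1\times S^{n-1})$.*

*(b) In this case $(a,t)\mapsto L_a+t$ identifies $(\mathcal V^\circ\times\mathbb X)/J$ homeomorphically with a whole connected component of the moduli space of compact embedded special Lagrangians. It identifies $(\mathcal V\times\mathbb X)/J$ with the closure of that component among integral currents.*

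*(c) If $\pi/2<F(Q)<3\pi/2$, then $\gamma$ contains no special Lagrangian integral cycle of any phase. In particular, for $n=3$ the class $\gamma$ contains one if and only if $F(Q)\le\pi/2$.*

The phases of $Z_+$ and $-Z_-$ are $F(Q)$ and $\pi-F(Q)$. So $F(Q)<\pi/2$ is the Thomas–Yau phase inequality [TY] for their connected sum. Gluing small necks requires the two phases to be nearly equal, whereas Theorem 3 covers the whole range.

Finally, let $E=\mathbb C/(\tau\mathbb Z+2i\mathbb Z)$, and let $\mathbb Z_2^2$ act on $E^3$ by changing an even number of signs. Let $Y_\tau$ be a projective crepant resolution of $E^3/\mathbb Z_2^2$. It is a simply connected Calabi–Yau threefold [Bo], and $\tau\to\infty$ is a large complex structure limit. The map $y/\tau$ induces its SYZ projection
$$\varpi:Y_\tau\to(\mathbb R/\mathbb Z)^3/\mathbb Z_2^2\cong S^3 .$$
Let $\alpha_\tau$ be the pullback of the flat Kähler class, and let $D_k$ be the exceptional divisors.

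**Theorem 4 (holonomy $SU(3)$).** *Let $\Gamma\subset(\mathbb R/\mathbb Z)^3$ be a tropical surface with a vertex. Let $\tau$ be large, and let $\alpha_\tau-\sum s_k[D_k]$ be a Kähler class with $|s|$ sufficiently small, depending on $\Gamma$ and $\tau$. For the Ricci-flat metric in this class, $Y_\tau$ contains a compact connected embedded special Lagrangian whose image under $\varpi$ is within Hausdorff distance $C/\tau$ of the image of $\Gamma$.*

We do not treat general curved SYZ fibrations, or tropical varieties of higher codimension.

### Method

In the sheared coordinate $z=y+\kappa x$, with $\kappa$ large, the problem becomes a uniformly elliptic convex obstacle problem. The shear is a form of the Lewy–Yuan rotation, and the convexity comes from [Yu].

The guiding example is $n=2$. There our equation is $\det D^2\phi=1$, the equation of normalized Ronkin functions of Harnack curves [MR], and Kenyon and Okounkov [KO] used the areas of holes as moduli. Affine and polyhedral obstacles for the Monge–Ampère equation appear in [Sa, Mo]. Doubling the graph and applying Allard's theorem follows [L1]. Our use of the boundary Harnack principle follows [AC].

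## 2. The obstacle problem

Let $d$ be the length of a shortest nonzero vector of $M$. Let $\rho_R$ be a radial mollifier supported in $B_R$.

### 2.1 A convex operator

Put $\kappa=\cot\frac{\pi}{4n}$ and
$$\theta(\mu)=\arg(1-\kappa\mu+i\mu)=\frac\pi2-\frac\pi{4n}-\arctan\big(\kappa-(1+\kappa^2)\mu\big).$$
Then $\theta'>0$, $\theta(0)=0$ and $\theta(1/\kappa)=\pi/2$. For symmetric $H$ put $\Theta(H)=\operatorname{tr}\theta(H)$. This is an analytic elliptic operator, and
$$\Theta(H)\le\frac\pi2\iff F\big(\kappa I-(1+\kappa^2)H\big)\ge\Big(n-\frac32\Big)\frac\pi2 .$$
The set $\{F\ge b\}$ is convex when $b\ge(n-2)\pi/2$ [Yu, Lemma 2.1]. Hence $\{\Theta\le\pi/2\}$ is convex. In particular,
$$\Theta(H)=\pi/2,\quad d\Theta_H(S)=0\quad\Longrightarrow\quad d^2\Theta_H(S,S)\ge0. \tag{1}$$

The set $\Sigma=\{H\ge0:\Theta(H)=\pi/2\}$ is compact. Define
$$G(H)=\max_{H_0\in\Sigma}d\Theta_{H_0}(H-H_0).$$
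This operator is convex and uniformly elliptic.

*For $H\ge0$, $G(H)$ has the same sign as $\Theta(H)-\pi/2$.* When $\Theta(H)\le\pi/2$, this follows from convexity of the sublevel set. When $\Theta(H)>\pi/2$, we have $tH\in\Sigma$ for some $t\in(0,1)$, and $G(H)\ge(1-t)\,d\Theta_{tH}(H)>0$.

A *supersolution* is a continuous function $w$ with $G(D^2w)\le0$ in the viscosity sense. Equivalently, $w$ satisfies each of the constant coefficient linear inequalities defining $G$ in the sense of distributions. Supersolutions are preserved by translation, convex combination and mollification.

For a convex function $g$, its Moreau envelope is
$$\mathcal Mg(z)=\min_y\Big(g(y)+\frac{|z-y|^2}{2\kappa}\Big).$$
It is convex and $C^{1,1}$, and it determines $g$. If $g$ is $C^1$, the minimizer satisfies $z=y+\kappa\nabla g(y)$, and $\nabla\mathcal Mg(z)=\nabla g(y)$. Where $g$ is $C^2$,
$$D^2\mathcal Mg=D^2g\,(I+\kappa D^2g)^{-1},\qquad \Theta(D^2\mathcal Mg)=F(D^2g). \tag{2}$$

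### 2.2 The least supersolution

Let $\psi$ be as in Theorem 1. There is a smooth convex function $\bar\phi$ with
$$\psi\le\bar\phi\le\psi+C_0,\qquad \sup F(D^2\bar\phi)<\pi/2 . \tag{3}$$
In type (F) take $\psi*\rho_R$ with $R$ large. In type (P) take $q$ plus a constant. Put
$$\bar v=\mathcal M\bar\phi,\qquad \hat\ell_m=\mathcal M\ell_m=\ell_m-\kappa|m|^2/2,\qquad \hat\psi=\max_{m\in A}\hat\ell_m .$$
Then $\bar v\ge\hat\psi$ and $\sup G(D^2\bar v)<0$. Define
$$v=\inf\{w: w\text{ is a supersolution and }w\ge\hat\psi\},\qquad \hat K_m=\{v=\hat\ell_m\}.$$
Let $U$ be the complement of the union of those $\hat K_m$ that have nonempty interior.

**Lemma 5.** *The function $v$ is a convex $C^{1,1}$ supersolution with $0\le D^2v\le I/\kappa$. The sets $\hat K_m$ are convex and at mutual distance at least $\kappa d$. The set $U$ is open, nonempty and connected. On $U$, $v$ is analytic and*
$$\Theta(D^2v)=\pi/2,\qquad 0<D^2v<I/\kappa .$$

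*Proof.* Let $w_1,w_2$ be competitors, and suppose $te_1+(1-t)e_2=0$ with $0\le t\le1$. Since $\hat\psi$ is convex, $tw_1(\cdot+e_1)+(1-t)w_2(\cdot+e_2)$ is again a competitor. Taking infima shows that $v$ is convex, hence continuous.

By Perron's method, $v$ is a supersolution and solves $G(D^2v)=0$ on $\{v>\hat\psi\}$. The nonnegative matrix-valued measure $D^2v$ satisfies a linear elliptic upper bound, so it is a bounded function. Then $\Theta(D^2v)\le\pi/2$ almost everywhere, which gives $D^2v\le I/\kappa$.

Each $\hat K_m$ is convex, and $\nabla v=m$ on it. The Lipschitz bound on $\nabla v$ gives the separation, so $U$ is open. Convex sets without interior are null sets, so $G(D^2v)=0$ almost everywhere in $U$. As $v\in C^{1,1}$, it is a viscosity solution there. The Evans–Krylov theorem [CC, Theorem 6.6] gives $v\in C^{2,\alpha}_{\rm loc}(U)$. Thus $v$ solves the analytic elliptic equation $\Theta(D^2v)=\pi/2$, and is analytic in $U$.

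Since $A$ affinely spans $\mathbb R^n$ and $v\ge\hat\ell_m$ for all $m\in A$, the function $v$ is not affine on any complete line. So no $\hat K_m$ contains a line. As $n\ge2$, each $\hat K_m$ with interior has connected boundary and a connected outer collar. Thin collars lie in $U$, and paths can be rerouted through them. Hence $U$ is nonempty and connected.

Let $\mathcal L=d\Theta_{D^2v}(D^2\,\cdot\,)$, a uniformly elliptic linear operator on $U$. Differentiating the equation in a constant direction $e\neq0$ and using (1) gives
$$\mathcal Lv_e=0,\qquad \mathcal Lv_{ee}\le0. \tag{4}$$
Suppose $v_{ee}$ vanishes at a point of $U$. By the strong maximum principle it vanishes on $U$. Then $(D^2v)e=0$ almost everywhere in $\mathbb R^n$, so $v$ is affine on lines parallel to $e$, which is impossible.

Hence $D^2v>0$ on $U$. The $n\ge2$ angles $\theta(\mu_j)$ of its eigenvalues are positive with sum $\pi/2$. Each is therefore less than $\pi/2$, that is, $D^2v<I/\kappa$. ∎

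### 2.3 Existence and uniqueness of the potential

Put $W=|z|^2/2-\kappa v$. Along any line, $W''>0$ almost everywhere: this holds in $U$ by Lemma 5, and the rest of the line is a locally finite union of intervals on which $v$ is affine. So $W$ is strictly convex. It grows quadratically, because $v\le\bar v$ and $D^2\bar\phi$ is bounded. Therefore
$$y(z)=\nabla W(z)=z-\kappa\nabla v(z)$$
is a homeomorphism of $\mathbb R^n$. It is an analytic diffeomorphism on $U$. Define
$$\phi(y)=\max_e\Big(v(y+e)-\frac{|e|^2}{2\kappa}\Big)=\frac1\kappa\Big(W^*(y)-\frac{|y|^2}2\Big), \tag{5}$$
where $*$ denotes the Legendre transform.

The first formula shows that $\phi$ is convex and that
$$\psi\le\phi\le\bar\phi . \tag{6}$$
The second shows that $\phi$ is $C^1$, with $\nabla\phi(y(z))=\nabla v(z)$. It follows that $v=\mathcal M\phi$ and $K_m=\hat K_m-\kappa m$. Thus $\operatorname{int}\mathcal A=y(U)$. By (2), on this set $\phi$ is analytic and
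$$F(D^2\phi)=\pi/2,\qquad D^2\phi>0,\qquad \Delta\phi\ge\pi/2. \tag{7}$$
So $\phi$ is a potential. Also, $v-\bar v$ is bounded, by (3) and (6).

**Lemma 6.** *Let $v_1$ be continuous, with $v_1-\bar v$ bounded above. Suppose $G(D^2v_1)\ge0$ on $\{v_1>\hat\psi\}$ in the viscosity sense. Then $v_1\le v$.*

*Proof.* Choose $\eta>0$ so small that $\bar v+\eta\sqrt{1+|z|^2}$ is a strict supersolution. For $t\in(0,1)$ put
$$w=(1-t)\,v*\rho_t+t\big(\bar v+\eta\sqrt{1+|z|^2}\big).$$
Then $w$ is smooth, $w\ge\hat\psi$, $G(D^2w)<0$, and $v_1-w\to-\infty$ at infinity. At a positive maximum of $v_1-w$ we would have $v_1>\hat\psi$, and hence $G(D^2w)\ge0$. So $v_1\le w$. Let $t\to0$. ∎

Let $\phi_1$ be any potential for $\psi$, and put $v_1=\mathcal M\phi_1$. Then $v_1\ge\hat\psi$, and $\{v_1=\hat\ell_m\}=\{\phi_1=\ell_m\}+\kappa m$. By (2), $G(D^2v_1)=0$ on $\{v_1>\hat\psi\}$. Elsewhere $D^2v_1=0$ almost everywhere. So $v_1$ is a competitor, and Lemma 6 gives $v_1=v$. This proves uniqueness.

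We record three consequences.

* In type (P), uniqueness shows that $\phi-q$ is $\Lambda$-periodic.
* There is at least one hole. Otherwise Lemma 6 would apply to $v+1$.
* **Minimality.** If the potential $\phi'$ of some $\psi'$ satisfies $\phi'\ge\psi$, then $\phi'\ge\phi$. Indeed, $\mathcal M\phi'$ is a competitor, and (5) preserves order. In particular, $\phi$ depends monotonically on $\psi$, and $\|\phi-\phi'\|_\infty\le\|\psi-\psi'\|_\infty$.

## 3. The free boundary and the proof of Theorem 1

Define
$$f:\mathbb R^n\to\mathbb C^n,\qquad f(z)=z-\kappa\nabla v(z)+i\nabla v(z).$$
This map parametrizes the graph of $\nabla\phi$. It is bi-Lipschitz, with left inverse $y+ix\mapsto y+\kappa x$. We have $f^*\omega=0$ and
$$f^*\Omega=\det(I-\kappa D^2v+iD^2v)\,dz.$$
This determinant has argument $\pi/2$ on $U$, so $f(U)$ is calibrated by $\operatorname{Im}\Omega$.

Let $\sigma_m(y+ix)=y+i(2m-x)$. This reflection fixes $f(\hat K_m)$ pointwise and changes the sign of $\operatorname{Im}\Omega$. On $X$ it induces complex conjugation.

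**Proposition 7.** *Let $m$ be active and $z_0\in\partial\hat K_m$. Near $f(z_0)$, the set $f(\overline U)\cup\sigma_mf(\overline U)$ is an embedded analytic special Lagrangian. Its two halves meet only along $f(\partial\hat K_m)$. Near $z_0$, the boundary $\partial\hat K_m$ is analytic with positive principal curvatures, and $v|_U$ extends analytically across it.*

*Proof.* Write $K=\hat K_m$ and $w=v-\hat\ell_m$. Near $z_0$, the set $U$ is the complement of $K$, so it is a Lipschitz domain.

*Step 1: the direction of $\nabla w$ converges.* Choose a ball $B_{2r}(z_1)\subset K$, with $r$ small. If $z\in U\cap B_r(z_0)$ and $e\in B_r(z_0-z_1)$, then $z-e\in K$. Convexity gives
$$w_e(z)\ge w(z)-w(z-e)=w(z)>0 .$$
By (4), these $w_e$ are positive solutions of $\mathcal Lu=0$. They vanish continuously on $\partial K$.

The boundary Harnack principle [FGMS, DS] applies to uniformly elliptic nondivergence operators with bounded coefficients in Lipschitz domains. It shows that the ratio of two such solutions is Hölder continuous up to the boundary. Applying it to a basis of directions $e$, we find that $\nabla w/|\nabla w|$ tends to a unit vector $\nu$ as $z\to z_0$ in $U$.

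*Step 2: the blow-up.* The functions $w_s(z)=s^{-2}w(z_0+sz)$ are bounded in $C^{1,1}_{\rm loc}$. Let $w_0$ be a subsequential $C^1_{\rm loc}$ limit as $s\to0$. By Step 1, $w_0(z)=g(\langle z,\nu\rangle)$ with $g$ nondecreasing. Since $g\ge0$ and $g(0)=0$, it vanishes on $(-\infty,0]$.

Let $K_0$ be the closed tangent cone of $K$ at $z_0$. Since $K\subset z_0+K_0$, the limit solves $G(D^2w_0)=0$ outside $K_0$. As $G(0)<0$, the cone $K_0$ contains the half-space $\{\langle z,\nu\rangle\le0\}$. Being convex and different from $\mathbb R^n$, it equals that half-space. On the other side, the equation reads $g''=1/\kappa$. Thus
$$w_0(z)=\frac{1}{2\kappa}\max(\langle z,\nu\rangle,0)^2 .$$

*Step 3: regularity.* The locally integral current
$$S=f_\#[\mathbb R^n]-(\sigma_mf)_\#[\mathbb R^n]$$
has no boundary. The parts over $K$ cancel, so near $f(z_0)$ it is calibrated by $\operatorname{Im}\Omega$. In particular it is area minimizing there, with support $f(\overline U)\cup\sigma_mf(\overline U)$.

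By Step 2, the rescalings of $f$ converge locally uniformly, with uniform bi-Lipschitz bounds. For $z'\perp\nu$, the limit sends $z'+t\nu$ to $z'+it\nu/\kappa$ when $t\ge0$, and is the identity when $t\le0$. So the tangent cone of $S$ is the plane $\Pi=\nu^\perp\oplus i\mathbb R\nu$ with multiplicity one. By Allard's theorem [Al], the support of $S$ is a smooth, hence analytic, minimal submanifold near $f(z_0)$. For $e$ as in Step 1, the sign of $\langle x-m,e\rangle$ distinguishes its two halves.

The map $y+ix\mapsto y+\kappa x$ is an isomorphism on $\Pi$. Hence $z$ is an analytic coordinate on this submanifold, and $v|_U$ extends analytically across $z_0$. The extension has Hessian $\kappa^{-1}\nu\otimes\nu$ at $z_0$. The extended function $w_\nu$ vanishes on $\partial K$ and has nonzero differential. So $\partial K$ is analytic, with outer normal $\nu$ at $z_0$.

*Step 4: curvature.* Let $\beta$ be a curve in $\partial K$ with $\beta(0)=z_0$ and $\beta'(0)=e\neq0$. Then $v_{ee}(z_0)=0$, while $v_{ee}>0$ in $U$. By (4) and Hopf's lemma, $v_{ee\nu}(z_0)>0$. Differentiating $\nabla v(\beta)=m$ twice gives
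$$\langle\beta''(0),\nu\rangle=-\kappa\,v_{ee\nu}(z_0)<0 .$$
So the principal curvatures are positive. ∎

**Proof of Theorem 1(a).** Only the statement about $\nabla\phi$ remains. Since $\phi-\psi$ is bounded, $\operatorname{int}P\subset\nabla\phi(\mathbb R^n)\subset P$. By (7), $\nabla\phi$ is a local diffeomorphism on $\operatorname{int}\mathcal A$. The fibres of $\nabla\phi$ are convex, so a fibre that meets $\operatorname{int}\mathcal A$ is a single point. The remaining fibres are the holes. The statement follows. In particular, $\phi^*$ is analytic on $\operatorname{int}P\setminus M$.

**Proof of (b).** Map the double of $\overline U$ to $X$ by $f$ on one copy and by $\bar f$ on the other. By Proposition 7, this is a special Lagrangian immersion of a connected analytic manifold. It is proper because $y(z)$ is a homeomorphism.

Two distinct points can have the same image only if they are the two copies of some $z\in U$. This happens exactly when $2\nabla v(z)\in2M$. By (a), such $z$ correspond to the inactive points of $M\cap\operatorname{int}P$. The two tangent planes are the graphs of $\pm D^2\phi$, which are transverse by (7).

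**Proof of (c).** Let $\mathcal I$ be the set of inactive points of $M\cap\operatorname{int}P$. For $m\in\mathcal I$, let $y_m\in\operatorname{int}\mathcal A$ satisfy $\nabla\phi(y_m)=m$, and let $\ell_m^0$ be the affine function tangent to $\phi$ at $y_m$. Put
$$\psi'=\max\Big(\psi,\ \max_{m\in\mathcal I}\ell_m^0+\delta\Big).$$
This function has the same type as $\psi$. Minimality gives $\phi\le\phi'\le\phi+\delta$. We may decrease $\delta$.

For small $\delta$, each active point $m$ stays active. To see this, fix a ball inside $K_m$. On it, $\nabla\phi'\to m$ uniformly as $\delta\to0$. If $m$ were inactive for $\phi'$ along a sequence $\delta\to0$, the ball would eventually meet no hole of $\phi'$. Then $\Delta\phi'\ge\pi/2$ there, which contradicts convergence to an affine function. There are finitely many active points, or finitely many modulo $Q\Lambda$, so one $\delta$ works for all of them.

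Suppose some $m\in\mathcal I$ is inactive for $\phi'$. The function $\phi'$ touches $\phi+\delta$ from below at $y_m$. So $\nabla\phi'(y_m)=m$, and both functions solve the equation near $y_m$. By the strong maximum principle they agree near $y_m$. Their Legendre transforms are analytic on the connected set $\operatorname{int}P\setminus M$, so they agree there. Hence $\phi'=\phi+\delta$ everywhere.

This is impossible. Indeed, $\phi$ has an active point $m_0$. It stays active with $\ell_{m_0}$ unchanged, so $\phi'=\ell_{m_0}\le\phi$ somewhere. Thus every point of $M\cap\operatorname{int}P$ is active for $\phi'$, and $L(\psi')$ is embedded by (b). ∎

**Lemma 8.** *If potentials $\phi_k$ converge locally uniformly to a potential $\phi$, their special Lagrangians converge as currents. If the limit is embedded, they converge smoothly on compact sets.*

*Proof.* As a current in $X$, $L(\psi)=f_\#[\mathbb R^n]-\bar f_\#[\mathbb R^n]$. The gradients $\nabla\phi_k$ converge locally uniformly. So the maps $f_k$ converge locally uniformly, and they are uniformly Lipschitz and uniformly proper. This gives convergence of currents. The currents are calibrated, so their mass measures converge, and Allard's theorem applies. ∎

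**Li's pair of pants.** Let $A$ be the vertex set of a unimodular simplex $P$, and let $h=0$. Li [L1] constructs a continuous convex function $u$ on $P$ that vanishes at the vertices. It is smooth in $\operatorname{int}P$, where $F(D^2u)=(n-1)\pi/2$. It has no subgradient at any boundary point other than a vertex.

It follows that each $y$ is a subgradient of $u$ at exactly one point, so $u^*$ is $C^1$ and is a potential. By uniqueness, $L(\psi)$ is Li's pair of pants. Theorem 1(a) supplies the positivity of principal curvatures left open in [L1].

## 4. The tropical limit: proof of Theorem 2

**Lemma 9.** *Let $\psi$ be of type (F) or (P), with corner locus $\Gamma$. Let $\phi$ be the potential of a possibly different function, and suppose $0\le\phi-\psi\le C_1$. Then the Hausdorff distance between $\mathcal A$ and $\Gamma$ is bounded in terms of $n$, $d$ and $C_1$.*

*Proof.* Suppose $y_0\in\Gamma$ and $B_r(y_0)$ misses $\mathcal A$. Then $\phi$ is affine on this ball. Choose distinct slopes $m,m'$ of $\psi$ at $y_0$, and a unit vector $e$ parallel to $m-m'$. We get
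$$rd\le\psi(y_0+re)+\psi(y_0-re)-2\psi(y_0)\le2C_1 .$$

Conversely, suppose $y_0\in\operatorname{int}\mathcal A$ and $\psi=\ell_m$ on $B_{2r}(y_0)$, with $r>C_1/d$. By convexity, $|\nabla\phi-m|\le C_1/r<d$ on $\overline B_r(y_0)$. So this ball can meet only the hole of slope $m$, on which $\phi-\ell_m$ attains its minimum. Consider
$$w=\phi-\ell_m-\frac{\pi}{4n}|y-y_0|^2.$$
On that hole $w<w(y_0)$. In the rest of the ball $w$ is subharmonic, by (7). Hence $w\ge w(y_0)\ge0$ somewhere on $\partial B_r(y_0)$. This gives $\pi r^2\le4nC_1$. ∎

Let $D$ bound the diameter of $\partial\psi(B_2(y))$ for all $y$. For $R\le\tau$, the function $\bar\phi=\psi_\tau*\rho_R$ satisfies
$$\psi_\tau\le\bar\phi\le\psi_\tau+DR,\qquad 0\le D^2\bar\phi\le (C_nD/R)\,I .$$
Fix $R$ large. Then (3) holds for $\psi_\tau$ with a constant independent of $\tau$. In type (P), $\psi_\tau$ has data $Q/\tau$ and $\tau\Lambda$, so Theorem 1 applies for large $\tau$.

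Let $L_\tau=L(\psi_\tau)$ if this is embedded. Otherwise use Theorem 1(c) with $\delta\le1$. By (6), the resulting potential satisfies
$$0\le\phi_\tau-\psi_\tau\le C_1, \tag{8}$$
with $C_1$ independent of $\tau$. In type (P), $L_\tau$ is invariant under the translations $\tau\lambda+iQ\lambda$, $\lambda\in\Lambda$, and so descends to a flat torus. Put $\tilde\phi_\tau(y)=\tau^{-1}\phi_\tau(\tau y)$, so that $|\tilde\phi_\tau-\psi|\le C_1/\tau$.

**(a)** The first assertion is Lemma 9.

For the second, let $g_1,g_2$ be convex with $|g_1-g_2|\le\epsilon$, and let $x\in\partial g_1(y)$. The minimizer $y'$ of $g_2(y')-\langle x,y'\rangle+\frac12|y'-y|^2$ satisfies $|y'-y|\le2\sqrt\epsilon$ and $x+y-y'\in\partial g_2(y')$. So the graphs of $\nabla\tilde\phi_\tau$ and $\partial\psi$ are within Hausdorff distance $C/\sqrt\tau$.

The same bound holds for their parts over $\tau^{-1}\mathcal A$ and $\Gamma$. Indeed, suppose the nearby point just found lies inside a hole, or inside a region where $\psi$ is affine. By the first assertion it is within $C/\sqrt\tau$ of the boundary of that set. We can move it there without changing $x$.

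**(b)** Let $\mathrm e_k$ be the $k$-th elementary symmetric function of the eigenvalues. On each of the two sheets, the volume form is $\operatorname{Im}\det(I+iD^2\phi_\tau)\,dy$. So the measure in question is
$$2\big(\mathrm e_1-\tau^{-2}\mathrm e_3+\tau^{-4}\mathrm e_5-\cdots\big)(D^2\tilde\phi_\tau)\,dy .$$
On a fixed ball $B$, each $\mathrm e_k$ is nonnegative, and its integral is at most
$$\int_B\det(I+D^2\tilde\phi_\tau)\le\operatorname{vol}\big((\mathrm{id}+\nabla\tilde\phi_\tau)(B)\big)\le C .$$
So only $\mathrm e_1$ contributes in the limit. The gradient of $\tilde\phi_\tau$ is continuous, and it is smooth off a locally finite union of smooth hypersurfaces. Hence $\mathrm e_1(D^2\tilde\phi_\tau)\,dy$ is the distributional Laplacian of $\tilde\phi_\tau$. It converges to $\Delta\psi$.

**(c)** Suppose $\Gamma$ is smooth. Every $m\in M\cap P$ is then the slope of $\psi_\tau$ on a closed polyhedron $C_m$ with nonempty interior. The inradii of these polyhedra tend to infinity uniformly with $\tau$.

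For the potential of $\psi_\tau$ we have $K_m\subset C_m$. By Lemma 9, $K_m$ contains all points of $C_m$ at distance greater than $C$ from $\partial C_m$. So for large $\tau$ every such $m$ is active, and $L_\tau=L(\psi_\tau)$. Moreover, $K_m$ and $C_m$ have the same recession cone.

The map $(y,x)\mapsto y+\kappa x$ is a homeomorphism from the graph of $\partial\psi_\tau$ onto $\mathbb R^n$. It takes the part over $\tau\Gamma$ to
$$\mathbb R^n\setminus\bigcup_m\operatorname{int}(C_m+\kappa m).$$
If $x,x'$ lie in a unimodular simplex, then $x-x'\in2M$ forces $x=x'$. Also $x+x'\in2M$ forces $x=x'$ to be a vertex. Hence $\Gamma^{PL}$ is homeomorphic to the double of the displayed set.

By monotonicity of $\partial\psi_\tau$, the polyhedra $C_m+\kappa m$ are at mutual distance at least $\kappa d$. Push $\partial\hat K_m$ radially onto $\partial(C_m+\kappa m)$ from an interior point of $\hat K_m$. This is possible because the recession cones agree, and it can be done within disjoint neighbourhoods of the polyhedra. We obtain a homeomorphism from $\overline U$ onto the displayed set. So $L_\tau$ is homeomorphic to $\Gamma^{PL}$.

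Finally, let $y_0$ be a vertex, and put $\psi^0(y)=\max\{\langle m,y\rangle:m\in\partial\psi(y_0)\}$. On each compact set, $\psi_\tau(\cdot+\tau y_0)-\tau\psi(y_0)$ equals $\psi^0$ for large $\tau$. The same holds for the corresponding sheared obstacles.

By (8), the translated potentials subconverge to a convex function $\phi_1$ with $0\le\phi_1-\psi^0\le C_1$. By stability of viscosity solutions, $\mathcal M\phi_1$ is a supersolution above $\hat\psi^0$, and is a solution where it exceeds $\hat\psi^0$. By Lemma 6, $\phi_1$ is the potential of $\psi^0$. Since $L(\psi^0)$ is Li's pair of pants, Lemma 8 finishes the proof. ∎

## 5. Flat tori: proof of Theorem 3

### 5.1 The volumes of the holes

Assume $F(Q)<\pi/2$. Let $\mathcal P$ be the set of potentials $\phi_c$, for $c\in\mathbb R^J$, modulo constants and with the uniform topology. The identity
$$\ell_m=q-c_m-\tfrac12\langle Q^{-1}(m-Qy),m-Qy\rangle$$
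gives a constant $C_Q$, independent of $c$, such that
$$K_m\ne\emptyset\quad\Longrightarrow\quad c_m\le c_{m'}+C_Q\ \text{ for all }m'. \tag{9}$$
Raising each $\ell_m$ until it touches $\phi_c$ does not change the potential. By (9), $\mathcal P$ is therefore a continuous image of a compact set, and so is compact.

Put $a_m=\operatorname{vol}K_m=\operatorname{vol}\{\nabla\phi=m\}$. The map $f$ descends to a Lipschitz map $\mathbb R^n/(I+\kappa Q)\Lambda\to\mathbb X$. It is homotopic to the linear parametrization of $Z_+$. So the quotient of $L(\psi)$ has class $\gamma$. The form $f^*\operatorname{Re}\Omega$ vanishes on $U$ and equals $dz$ on the holes. Hence
$$\sum_{m\in J}a_m=\int_{Z_+}\operatorname{Re}\Omega=V .$$

Convergence in $\mathcal P$ implies uniform convergence of gradients, so each $a_m$ is upper semicontinuous. Their sum is constant, so each is continuous.

**Proposition 10.** *The map $a:\mathcal P\to\mathcal V$ is a homeomorphism.*

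*Proof.* By compactness, it suffices to prove that it is bijective.

*Surjectivity.* We use Alexandrov's monotonicity method. Given $b\in\mathcal V$, choose $m_0$ with $b_{m_0}>0$. Consider the closed set
$$\{c:\ c_{m_0}=0,\ \ a_m(c)\le b_m\text{ for all }m\ne m_0\}.$$
By (9), it contains every $c$ with $c_{m_0}=0$ whose other entries exceed $C_Q$. On this set $a_{m_0}\ge b_{m_0}>0$, so (9) gives $c_m\ge-C_Q$ for all $m$. Hence $\sum c_m$ attains a minimum on it.

Suppose $a_m<b_m$ at the minimum, for some $m\ne m_0$. Decrease $c_m$ slightly. This raises $\phi$, so it can only shrink the other contact sets. By continuity, $a_m<b_m$ still holds. This contradicts minimality of $\sum c_m$. Thus $a=b$.

*Injectivity.* Suppose $\phi$ and $\phi'$ have the same volumes, and hence the same active points. Normalize the periodic function $v'-v$ to have minimum zero. We show that its zero set is open. Let $z_0$ be a zero, and put $x_0=\nabla v(z_0)=\nabla v'(z_0)$.

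If $x_0$ is not an active point, then $z_0\in U\cap U'$, and the strong maximum principle gives $v'=v$ near $z_0$.

If $x_0=m$ is active, then $z_0\in\hat K_m\cap\hat K'_m$, so $\hat\ell_m=\hat\ell'_m$. Since $v'\ge v$, we get $\hat K_m'\subset\hat K_m$. These convex bodies have equal volume, so they coincide. Thus $v'-v$ and its gradient vanish on $\hat K_m$. Outside it, both functions solve the same equation and are smooth up to the boundary. Hopf's lemma and the strong maximum principle give $v'=v$ near $z_0$.

So $v'=v$ everywhere. ∎

For $a\in\mathcal V^\circ$, the manifold $L_a$ is the double of an $n$-torus with $N$ disjoint smooth balls removed. This is $T^n\#T^n\#(N-1)(S^1\times S^{n-1})$. Together with Theorem 1(b), this proves Theorem 3(a).

### 5.2 The moduli space

Suppose $L_a+t=L_{a'}$, with $t=s+i\xi$. The sheet $\{y+i\nabla\phi(y)\}$ over $\operatorname{int}\mathcal A$ is distinguished from the other sheet by its tangent planes, which are graphs of positive definite matrices. It is connected. So, after changing $\xi$ by an element of $2M$,
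$$\nabla\phi'(y+s)=\nabla\phi(y)+\xi$$
on $\operatorname{int}\mathcal A$. The identity extends over the holes, where both sides are constant.

Since there is a hole, $\xi\in M$. Since $\nabla\phi-Qy$ and $\nabla\phi'-Qy$ have mean zero, $\xi=Qs$. Thus $t=Q^{-1}\xi+i\xi$ and $a'=a_{\bullet-\xi}$. Conversely, such a translation takes $L_a$ to $L_{a'}$, because $q+(\phi-q)(\cdot-s)$ is the potential with shifted coefficients and $\xi\equiv-\xi \pmod{2M}$.

So $(a,t)\mapsto L_a+t$ is injective on $(\mathcal V\times\mathbb X)/J$. By Lemma 8 and compactness, it is a topological embedding into the space of currents. On $(\mathcal V^\circ\times\mathbb X)/J$ it is continuous for the smooth topology.

By McLean's theorem [Mc], the moduli space near an embedded $L_a$ is a manifold of dimension $b_1(L_a)$. For $n\ge3$,
$$b_1(L_a)=2n+N-1=\dim(\mathcal V^\circ\times\mathbb X).$$
By invariance of domain, our family is open in the moduli space. Any limit of its members is some $L_a+t$ with $a\in\mathcal V$. If this limit is embedded, then $a\in\mathcal V^\circ$. So the family is also closed. It is connected, and part (b) follows.

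### 5.3 Sharpness

Assume $\pi/2<F(Q)<3\pi/2$. Diagonalize $Q$, with eigenvalues $\tan\theta_j$ and $0<\theta_j<\pi/2$. Let $V_0$ be the common volume of $Z_\pm$. A special Lagrangian cycle of any phase in the class $\gamma$ would have mass
$$\Big|\int_\gamma\Omega\Big|=2V_0|\sin F(Q)| .$$
It suffices to find a constant form of comass one with a larger integral over $\gamma$.

For $S\subset\{1,\dots,n\}$ of even size, put
$$\beta_S=\sum_{j\notin S}\theta_j,\qquad \beta_S'=\sum_{j\in S}(\pi/2-\theta_j).$$
Then $F(Q)=\beta_S-\beta'_S+|S|\pi/2$.

*Case 1: $\beta_S+\beta'_S<\pi/2$ for some $S$.* The set $S$ is nonempty, since $F(Q)>\pi/2$. It is not the full set, since that would give $n\ge4$ and $F(Q)>3\pi/2$. So $\beta_S,\beta'_S>0$. Let $\Omega_S$ be obtained from $\Omega$ by conjugating the factors indexed by $S$. The form $\operatorname{Im}\Omega_S$ has comass one, and
$$\Big|\int_\gamma\operatorname{Im}\Omega_S\Big|=2V_0\sin(\beta_S+\beta'_S)>2V_0|\sin(\beta_S-\beta'_S)|=2V_0|\sin F(Q)| .$$

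*Case 2: $\beta_S+\beta'_S\ge\pi/2$ for all $S$.* The characterizing angles between the oriented planes of $Z_+$ and $Z_-$ are obtained from the numbers $2\theta_j$ by replacing an even number of them by their supplements. So their sum is at least $\pi$. Under this condition, Nance's theorem [Na], [Ha, Chapter 7] gives a constant form of comass one that calibrates both $Z_+$ and $-Z_-$. Its integral over $\gamma$ is $2V_0>2V_0|\sin F(Q)|$.

For $n=3$ we always have $F(Q)<3\pi/2$. When $F(Q)=\pi/2$, the cycle $Z_+-Z_-$ is itself special Lagrangian. This completes (c). ∎

## 6. Proof of Theorem 4

Take $M=\Lambda=\mathbb Z^3$. A translate of $\Gamma$ is the corner locus of some $\psi$ of type (P). Replacing $\psi$ by $4\psi$, we may assume $Q\Lambda\subset4\mathbb Z^3$. The torus $\mathbb X$ associated with $\psi_\tau$ is then $E^3$.

By Proposition 10 and (8), we can choose a potential $\phi$ with $0\le\phi-\psi_\tau\le C$ whose volumes $a_m$, $m\in J$, are positive and pairwise distinct. Let $L\subset E^3$ be its special Lagrangian. It is compact, connected, analytic and embedded. For $p\in E^3$, write $p_1,p_2,p_3$ for its coordinates.

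*Step 1: each map $L\to E$, $p\mapsto p_j$, has fibres of dimension at most one.* Suppose a fibre contains a surface. The boundaries of the holes contain no planar pieces, so part of this surface lies over $\operatorname{int}\mathcal A$. Then $\partial_j\phi$ equals a constant $b$ on an open piece of a plane $\{y_j=k\}$.

Let $r$ be the reflection in that plane, and let $r'$ be the reflection in $\{x_j=b\}$. The functions $\phi$ and $\phi\circ r+2b(y_j-k)$ solve the same analytic elliptic equation with the same Cauchy data. So they agree on an open set. Their Legendre transforms are analytic off the discrete set $M\cup r'M$, so the two functions agree everywhere.

It follows that $r'M=M$ and $a_{r'm}=a_m$. Since the volumes are distinct, $r'm-m\in Q\Lambda$ for every $m$. Comparing $m$ with $m+e_j$ gives $2e_j\in Q\Lambda\subset4\mathbb Z^3$, a contradiction.

In particular, the critical set of $p\mapsto p_j$ is a proper analytic subset of $L$, so it has dimension at most two.

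*Step 2: a generic translate has only transverse double points in the quotient.* The fixed loci of $\mathbb Z_2^2$ have real dimension two. So $L+t$ avoids them for almost every $t\in E^3$.

Let $g_j$ be the nontrivial element that fixes the $j$-th coordinate. For $p,p'\in L$, the equation $p+t=g_j(p'+t)$ says
$$p_j=p'_j,\qquad p_k+p'_k=-2t_k\quad(k\ne j).$$
Consider the pairs with $p_j=p'_j$. By Step 1, those for which $p$ is critical form a set of dimension at most three. Its image under $(p_k+p'_k)_{k\neq j}$ is a null set in $E^2$. The remaining pairs form a smooth four-manifold, to which Sard's theorem applies. So $L+t$ is transverse to $g_j(L+t)$ for almost every $t$.

At a triple point we would have $p+t=g_j(p'+t)=g_k(p''+t)$ with $j\ne k$. Then $p_j=p_j'$ and $p_k=p_k''$. By Step 1, such triples form a set of dimension at most five. They determine $2t\in E^3$ by a linear formula. So for almost every $t$ there are no triple points.

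Choose such a $t$ within distance one of the translation that restores the position of $\tau\Gamma$. We obtain a compact connected immersed special Lagrangian $L'$ in the smooth part of $E^3/\mathbb Z_2^2$, with only transverse double points. By Lemma 9, $\varpi(L')$ is within Hausdorff distance $C/\tau$ of the image of $\Gamma$.

*Step 3: the Ricci-flat metric.* Let $\omega_s$ be the Ricci-flat form in the class $\alpha_\tau-\sum s_k[D_k]$. By [To, Theorem 1.1], as $s\to0$ these forms converge, smoothly on compact sets away from the exceptional divisors, to the singular Ricci-flat metric on $E^3/\mathbb Z_2^2$. That metric is the flat one.

The forms $\omega_s$ and $\operatorname{Re}\Omega$ pull back to exact forms on $L'$. So the map on normal fields
$$\xi\mapsto(\exp_\xi^*\omega_s,\ \exp_\xi^*\operatorname{Re}\Omega)$$
takes values in exact forms. For the flat metric, its linearization at zero is $\beta\mapsto(d\beta,\pm d{*}\beta)$ on one-forms. This is surjective onto pairs of exact forms in Hölder spaces [Mc]. For small $s$, the implicit function theorem gives a nearby immersion that is special Lagrangian for $\omega_s$. It still has only transverse double points.

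*Step 4: removing the double points.* Y.-I. Lee proved that a compact connected immersed special Lagrangian in a Calabi–Yau threefold, with only transverse double points, is a limit of compact embedded special Lagrangians [YL]; see also [Jo, Theorem 9.5]. They are obtained by inserting small Lawlor necks, so they are connected and converge in Hausdorff distance. Applying this to the immersion of Step 3 proves the theorem. ∎

## References

[AC] I. Athanasopoulos, L. Caffarelli, *A theorem of real analysis and its application to free boundary problems*, Comm. Pure Appl. Math. 38 (1985).

[Al] W. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[Bo] C. Borcea, *Calabi–Yau threefolds and complex multiplication*, in Essays on Mirror Manifolds, International Press, 1992.

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CLL] S.-K. Chiu, Y. Li, Y.-S. Lin, *From tropical curves to special Lagrangians*, arXiv:2509.04843.

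[DL] D. A. Lee, *Connected sums of special Lagrangian submanifolds*, arXiv:math/0303224.

[DS] D. De Silva, O. Savin, *A short proof of boundary Harnack inequality*, arXiv:1909.00062.

[FGMS] E. Fabes, N. Garofalo, S. Marín-Malave, S. Salsa, *Fatou theorems for some nonlinear elliptic equations*, Rev. Mat. Iberoamericana 4 (1988).

[Ha] F. R. Harvey, *Spinors and Calibrations*, Academic Press, 1990.

[Hi] J. Hicks, *Tropical Lagrangian hypersurfaces are unobstructed*, J. Topol. 13 (2020).

[Im] Y. Imagi, *Surjectivity of a gluing construction in special Lagrangian geometry*, arXiv:1112.4309.

[Jo] D. Joyce, *Special Lagrangian submanifolds with isolated conical singularities. V*, J. Differential Geom. 63 (2003).

[KO] R. Kenyon, A. Okounkov, *Planar dimers and Harnack curves*, Duke Math. J. 131 (2006).

[L1] Y. Li, *Special Lagrangian pair of pants*, arXiv preprint, October 2023.

[L2] Y. Li, *Calibrated submanifolds, adiabatic limit, and gradient graphs*, arXiv:2608.19700.

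[Ma] D. Matessi, *Lagrangian pairs of pants*, Int. Math. Res. Not. 2021, no. 15.

[Mc] R. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. 6 (1998).

[Mi] G. Mikhalkin, *Examples of tropical-to-Lagrangian correspondence*, Eur. J. Math. 5 (2019).

[Mo] C. Mooney, *Solutions to the Monge–Ampère equation with polyhedral and Y-shaped singularities*, arXiv:2004.06696.

[MR] G. Mikhalkin, H. Rullgård, *Amoebas of maximal area*, arXiv:math/0010087.

[Na] D. Nance, *Sufficient conditions for a pair of n-planes to be area-minimizing*, Math. Ann. 279 (1987).

[Sa] O. Savin, *The obstacle problem for Monge–Ampère equation*, Calc. Var. Partial Differential Equations 22 (2005).

[To] V. Tosatti, *Limits of Calabi–Yau metrics when the Kähler class degenerates*, J. Eur. Math. Soc. 11 (2009).

[TY] R. Thomas, S.-T. Yau, *Special Lagrangians, stable bundles and mean curvature flow*, Comm. Anal. Geom. 10 (2002).

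[YL] Y.-I. Lee, *Embedded special Lagrangian submanifolds in Calabi–Yau manifolds*, Comm. Anal. Geom. 11 (2003).

[Yu] Y. Yuan, *Global solutions to special Lagrangian equations*, Proc. Amer. Math. Soc. 134 (2006).
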